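\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\dist}{dist}

\title{Solving Planar Linear Systems Below the\\ Nested Dissection Bound via Marching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
After a planar matrix of order $n$ has been factorized by nested dissection, each right-hand side costs $O(n\log n)$ operations, and no elimination ordering does better on the square grid.
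We show that this cost is not inherent.
Over any field, every linear system whose graph is planar, or local on a two-dimensional grid, is solved exactly by a linear circuit of size $O(n(\log n)^{2/3}(\log\log n)^{1/3})$.
Over any fixed finite field, the size is $O(n)$, which is optimal.
The circuit depends on the matrix, which need not be symmetric, definite, generic, or of full rank.
As a consequence, every linear code with planar or two-dimensionally local parity checks has an encoder of linear size.
\end{abstract}

\section{Introduction}

Nested dissection was introduced by George~\cite{George} in 1973 as an elimination ordering for the equations of a square mesh.
With $n$ unknowns, it produces triangular factors with $O(n\log n)$ nonzeros, after which each right-hand side takes $O(n\log n)$ operations.
In the same year, Hoffman, Martin, and Rose~\cite{HMR} proved that every ordering of the mesh creates $\Omega(n\log n)$ fill.
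Lipton, Rose, and Tarjan~\cite{LRT} extended the upper bound in 1979 to positive definite matrices with any planar graph, and Alon and Yuster~\cite{AY} later adapted the method to nonsingular matrices over arbitrary fields.
Singular pivot blocks can also be handled by passing unresolved equations up the elimination tree~\cite{FHT,Solomonik}.
Fast matrix multiplication lowers the exponent of the factorization to $\omega/2$, which Curticapean and Wang~\cite{CW} recently showed to be optimal for the related problem of counting weighted planar perfect matchings.
For the cost per right-hand side, however, we know of no exact method over a general field that improves on $n\log n$ for all planar matrices, or even for all matrices supported on the grid.

Faster methods are known under further hypotheses.
The marching algorithms of Bank and Rose~\cite{BankRose,Bank} solve five-point difference equations with nonvanishing couplings in $O(n)$ exact operations per right-hand side.
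Compressed multifrontal solvers for elliptic problems~\cite{XCGL} and iterative solvers for planar Laplacians~\cite{KM} have linear or nearly linear cost, but they are approximate and rely on analytic properties of the matrix.
Over a fixed finite field, applying Lupanov's tabulation method~\cite{Lupanov} to the dense blocks of nested dissection gives $O(n\log\log n)$ operations.

We resolve the question of whether $n\log n$ operations are necessary.
Every planar system can be solved with
\[
O\big(n(\log n)^{2/3}(\log\log n)^{1/3}\big)
\]
operations and stored coefficients over any field, and with $O(n)$ over a fixed finite field.
Like the fill bounds above, these results count the work per right-hand side and exclude preprocessing of the matrix.

The main difficulty is that marching, which computes unknowns one after another from a few guessed values, breaks down for a general matrix.
A region may leave some of its outgoing values undetermined while imposing constraints on the incoming ones, and this can happen at every length scale.
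We delay these parameters and constraints, keep only a basis of each, and resolve them in larger regions.
A region then costs its boundary size times the number of delayed quantities, whereas nested dissection pays the square of the boundary size.
To bound the number of delayed quantities, we follow the rank transmitted across a strip of the grid.
This rank can only fall as the strip widens, so it is nearly constant over most ranges of scales.
Within such a range, a local change of variables makes marching almost exact on thin parallelograms of a random orientation.

Section~\ref{sec:bg} fixes the cost model and reviews nested dissection and marching.
The remaining sections contain our results:
\begin{itemize}
\item in Section~\ref{sec:march}, we give a two-pass marching algorithm for arbitrary systems, with cost governed by a rank deficiency,
\item in Section~\ref{sec:grid}, which contains the central argument, we bound this deficiency on average and obtain both circuit bounds for grids,
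\item in Section~\ref{sec:planar}, we transfer the bounds to all planar systems at a constant-factor loss and apply them to linear codes.
\end{itemize}
All results are for exact arithmetic, and we make no claim of numerical stability.

\section{Background}
\label{sec:bg}

\subsection{Notation and Cost Model}

A \emph{linear circuit} over a field $\F$ is a straight-line program whose gates compute $\alpha x+\beta y$ for constants $\alpha,\beta\in\F$.
Its size is the number of gates.
A right-hand side $b$ is \emph{consistent} for a matrix $A$ if $b\in\range A$.
A \emph{solver} for $A$ is a linear circuit that maps every consistent $b$ to a solution of $Ax=b$.
We write $H^-$ for any matrix with $HH^-H=H$.
Logarithms are in base two, and
\[
\varphi(x)=(\log x)^{2/3}(\log\log x)^{1/3}\quad(x\ge4),\qquad \varphi(x)=1\quad(x<4).
\]

To treat finite and infinite fields together, we allow larger gates.
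A \emph{$c$-gate} applies a fixed $c\times 2c$ matrix to any $2c$ available scalars.

\begin{proposition}[Lupanov~\cite{Lupanov}]
\label{prop:lupanov}
Over a fixed finite field, a $c$-gate with $c\ge2$ can be replaced by $O(c^2/\log c)$ ordinary gates.
\end{proposition}
\begin{proof}
For large $c$, divide the inputs into groups of size $\lfloor\frac12\log_{|\F|}c\rfloor$ and compute all linear forms in each group, of which there are at most $\sqrt c$.
Each output is a sum of $O(c/\log c)$ of these forms.
\end{proof}

From Section~\ref{sec:nd} through Theorem~\ref{thm:grid}, we fix $c$, count $c$-gates, and measure dimensions and numbers of variables and equations \emph{in units of $c$}.
A product with a dense $a\times a'$ matrix then costs $O((a+1)(a'+1))$, and adding vectors of length $a$ costs $O(a+1)$, uniformly in $c$.
Only Corollary~\ref{cor:finite} uses $c>1$.

\subsection{Networks of Equations}

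We describe sparse systems in the manner of Forney's normal realizations~\cite{Forney}.

\begin{definition}[Network]
A \emph{network} consists of \emph{nodes} and scalar variables called \emph{wires}, each wire being attached to one or two nodes.
Every node holds linear equations in its wires.
The \emph{width} of a node is the larger of its numbers of wires and equations, and the width of a network is the maximum over its nodes.
For a set $P$ of nodes, $\partial P$ is the set of wires joining $P$ to other nodes.
The space $W(P)\subseteq\F^{\partial P}$ consists of the boundary values that extend to a solution of the homogeneous equations of $P$.
The \emph{interior system} of $P$ consists of its equations with the wires in $\partial P$ set to zero.
\end{definition}

A network is \emph{planar} if its nodes and shared wires form a planar multigraph.
A \emph{grid network} of side $L$ has one node at each point of $\{1,\dots,L\}^2$, and its shared wires join points at distance one.
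A wire, or a bundle of parallel wires, may be subdivided by a \emph{copy node} that equates the values on its two sides.

One system \emph{reduces} to another \emph{at cost $C$} if two linear circuits of total size $C$ do the following.
The first maps each consistent $b$ to a consistent right-hand side $b'$ of the second system.
The second maps $b$ and any solution for $b'$ to a solution for $b$.
Costs add when reductions are composed.

The graph of a square matrix joins $i\ne j$ if $a_{ij}\neq0$ or $a_{ji}\ne0$.
A matrix with at most $n$ rows and columns is \emph{local} if these can be placed on a grid of side $O(\sqrt n)$, with $O(1)$ at each point, so that each nonzero joins a row and a column at distance $O(1)$.
The following is a standard vertex-splitting construction (compare~\cite{AY}).

\begin{proposition}
\label{prop:convert}
An $n\times n$ system with a planar graph reduces at cost zero to a planar network with $O(n)$ nodes and width at most $6$.
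A local system reduces at cost zero to a grid network of side $O(\sqrt n)$ and width $O(1)$.
\end{proposition}
\begin{proof}
In the planar case, replace vertex $i$ by a path with one node per incident edge, in the order of the embedding, or by a single node if $i$ is isolated.
The path carries a copy of $x_i$ and a partial sum of equation $i$.
Each edge $ij$ carries copies of $x_i$ and $x_j$.
In the local case, copy each variable along shortest grid paths to the equations that use it.
\end{proof}

\subsection{Nested Dissection with Delayed Constraints}
\label{sec:nd}

Eliminating the interior of a region may leave equations that involve only its boundary.
Only a basis of them needs to be kept.
This device underlies the low-treewidth elimination algorithms of F\"urer, Hoppen, and Trevisan~\cite{FHT} and of Solomonik~\cite{Solomonik}, who calls the removal of dependent constraints peeling.
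We use it with an arbitrary solver for the interior.

\begin{lemma}[Contraction]
\label{lem:contract}
Suppose the interior system of $P$ has a solver of size $\tau$.
At cost $2\tau+O(\sum_{v\in P}(\operatorname{width}(v)+1)^2)$, the set $P$ can be replaced by one node with wires $\partial P$, at most $|\partial P|$ equations, and the same space $W(P)$.
In particular, $O(1)$ nodes of width at most $B$, where $B\ge1$, can be contracted at cost $O(B^2)$.
\end{lemma}
\begin{proof}
Write the equations of $P$ as $Cx+C'x'=b$, where $x'$ holds the wires in $\partial P$.
If the solver applies the matrix $G$, then $\Pi=I-CG$ has kernel $\range C$.
Hence $x'$ extends to a solution exactly when $\Pi C'x'=\Pi b$.
Give the new node a maximal independent set of rows of $\Pi C'$.
For consistent $b$, the vector $\Pi b$ lies in the range of $\Pi C'$, so the discarded equations follow from those kept.
One call to the solver gives $\Pi b$, and a second recovers $x=G(b-C'x')$.
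For the last claim, take $G=C^-$ as a dense matrix.
\end{proof}

On a grid of side $L$, contracting the squares of side $2,4,8,\dots$ in turn costs $O(L^2)$ per level.
This is the nested dissection bound $O(L^2\log L)$.
Marching avoids the intermediate levels.

\begin{example}
\label{ex:march}
Consider five-point equations in which the equation at $(u,v)$ has a nonzero coefficient on $x_{u+1,v}$ whenever $u<L$.
Set the first column of unknowns to zero and compute the others from left to right.
The equations in the last column leave $L$ residuals.
A precomputed $L\times L$ matrix converts these into the correct first column, and a second pass gives the solution, for a total of $O(L^2)$ operations~\cite{BankRose,Bank}.
If a constant fraction of the coefficients vanish, the same procedure needs $\Theta(L^2)$ guesses, and the correction is as large as the original problem.
\end{example}

\section{Adapting the Marching Method to Deficient Blocks}
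\label{sec:march}

\subsection{Transmission Rank}

\begin{definition}[Transmission Rank]
For a subspace $W\subseteq\F^X\oplus\F^Y$ with projections $W_X$ and $W_Y$, let
\begin{align*}
t(W)&=\dim W-\dim(W\cap\F^X)-\dim(W\cap\F^Y)\\
&=\dim W_X-\dim(W\cap\F^X)=\dim W_Y-\dim(W\cap\F^Y).
\end{align*}
\end{definition}

This is the state dimension of $W$ across the cut, and the next two lemmas are familiar from realization theory~\cite{Forney}.
Coordinates that vanish on $W$ can be dropped without changing $t(W)$.

\begin{lemma}
\label{lem:t}
The transmission rank has the following properties.
\begin{enumerate}
\item[(a)] It is additive over direct sums, and $t(W)\le\min(|X|,|Y|)$.
\item[(b)] Passing to a subspace of codimension at most $J$ changes it by at most $J$.
In particular, setting $J$ wires of $P$ to zero changes $t(W(P))$ by at most $J$.
\item[(c)] If $W$ is a composition of linear relations, then $t(W)$ is at most the transmission rank of each factor.
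\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is immediate.
For (b), in a step of codimension one the dimension of $W$ falls by one, and each of the two intersections loses at most one dimension.
For (c), it suffices to treat two factors.
If $W'$ is the factor on the side of $X$, then $W_X\subseteq W'_X$ and $W\cap\F^X\supseteq W'\cap\F^X$.
The other side is symmetric.
\end{proof}

\begin{lemma}[Splitting]
\label{lem:split}
Consider a node of width at most $B$, where $B\ge1$, with wires $X\sqcup Y$ and homogeneous solution space $W$.
At cost $O(B^2)$, it can be replaced by two nodes of width $O(B)$, holding $X$ and $Y$ respectively and joined by $t(W)$ new wires.
The pair has the same space $W$.
\end{lemma}
\begin{proof}
The row space of the equations is $W^\perp$.
Its subspaces supported on $X$ and on $Y$ are the annihilators of $W_X$ and $W_Y$, so their sum has codimension $\dim W_X+\dim W_Y-\dim W=t(W)$ in $W^\perp$.
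Extend bases of these two subspaces to a basis of $W^\perp$, and transform the right-hand side by one dense product.
Give each one-sided equation to the corresponding node.
Replace each remaining equation $f(x)+g(y)=\beta$ by $z=f(x)$ and $z+g(y)=\beta$, where $z$ is a new wire.
\end{proof}

\subsection{Two-Pass Marching Algorithm}

\begin{definition}[Marching Hierarchy]
A \emph{marching hierarchy} is an ordering of the nodes together with a rooted tree of intervals in this ordering, called \emph{blocks}.
The root contains all nodes, the leaves are single nodes, and each non-leaf block is partitioned by its at most four children.
A wire in $\partial Q$ is an \emph{input} of the block $Q$ if its other end precedes $Q$, and an \emph{output} otherwise.
Let $t(Q)$ be the transmission rank of $W(Q)$ between inputs and outputs.
The \emph{deficiency} of $Q$ is
\[
\delta(Q)=|\partial Q|-2t(Q).
\]
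\end{definition}

Thus $\delta(Q)=0$ exactly when the equations of $Q$ define a bijection from inputs to outputs.
If $Q$ is partitioned into blocks $Q_i$, with $J$ wires between different parts, then
\begin{equation}
\label{eq:subdivide}
\sum_i\delta(Q_i)\le\delta(Q)+8J.
\end{equation}
Indeed, setting these wires to zero turns $W(Q)$ into a direct sum, so Lemma~\ref{lem:t} gives $t(Q)\le\sum_it(Q_i)+3J$, while $\sum_i|\partial Q_i|=|\partial Q|+2J$.

For each block we now define an output $y_Q(x,b)$ and a residual $r_Q(x,b)$, both linear in the input $x$ and the right-hand side $b$, and a matrix $G_Q$.
For consistent $b$, they will satisfy
\begin{equation}
\label{eq:invariant}
(x,y)\text{ extends to a solution in }Q\iff
\begin{cases}
r_Q(x,b)=0,\\
y\in y_Q(x,b)+\range G_Q.
\end{cases}
\end{equation}

We first describe the solutions in $Q$ through a parameter vector $z$, in the form
\begin{equation}
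\label{eq:param}
r^0(x,b)+Hz=0,\qquad y=y^0(x,b)+\Gamma z.
\end{equation}
For a leaf, $z$ holds all wires other than the inputs.
The first relation is then the system of the node, $y^0=0$, and $\Gamma$ selects the outputs.
For a block with children $Q_i$, let $z=(z_i)$ and visit the children in order, giving $Q_i$ the outputs $y_{Q_i}+G_{Q_i}z_i$.
Each input of $Q_i$ is an input of $Q$ or an output of an earlier child, so it is available when needed.
The residuals of the children and the outputs of $Q$ are linear in $(x,b,z)$.
By \eqref{eq:invariant} for the children, this gives \eqref{eq:param}.

Let the columns of $N$ be a basis of $\ker H$.
The first relation in \eqref{eq:param} is solvable exactly when $(I-HH^-)r^0=0$, and its solutions are then $z=Nz'-H^-r^0$.
Hence \eqref{eq:invariant} holds with
\begin{equation}
\label{eq:merge}
y_Q=y^0-\Gamma H^-r^0,\qquad r_Q=(I-HH^-)r^0,\qquad G_Q=\Gamma N.
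\end{equation}
Finally, we discard redundant constraints and parameters.
Keep a maximal set of entries of $r_Q$ whose coefficient vectors in $x$ are independent.
Keep a maximal independent set of columns of $G_Q$, along with the matching columns of $N$.
For consistent $b$, the full residual vanishes at some $x$, so \eqref{eq:invariant} is preserved.

Let $R$ be the coefficient matrix of $x$ in $r^0(x,b)$.
The matrices $H,\Gamma,N,R$ depend on $Q$ but not on $b$, and Algorithm~\ref{alg:march} treats them as constants.

\begin{algorithm}[ht]
\caption{March($b$)}
\label{alg:march}
\begin{algorithmic}[1]
\Require A network with a marching hierarchy and a consistent right-hand side $b$.
\Ensure Values of all wires that solve the network.
\State Call \textsc{Trial} and then \textsc{Final} on the root, with empty vectors $x$ and $z'$.
\Procedure{Trial}{$Q,x$}
\State If $Q$ is a leaf, evaluate $y^0$ and $r^0$ directly.
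\State Otherwise, obtain them by calling \textsc{Trial} on the children in order.
\State Store $r^0$ and $x^0=x$, and return $y_Q$ and $r_Q$ from \eqref{eq:merge}.
\EndProcedure
\Procedure{Final}{$Q,x,z'$}
\State $z=Nz'-H^-\big(r^0+R(x-x^0)\big)$
\State If $Q$ is a leaf, assign $z$ to its wires other than the inputs.
\State Otherwise, call \textsc{Final}$(Q_i,x_i,z_i)$ on the children in order, where $x_i$ holds the values assigned to the inputs of $Q_i$.
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{theorem}
\label{thm:march}
For a block $Q$ with children $Q_i$, let $d(Q)=\sum_i\delta(Q_i)$ and $B(Q)=\sum_i|\partial Q_i|$.
Algorithm~\ref{alg:march} is a solver of size
\[
O\Big(\sum_{\text{nodes }v}(\operatorname{width}(v)+1)^2+\sum_{\text{non-leaf }Q}(d(Q)+1)(B(Q)+1)\Big).
\]
\end{theorem}
\begin{proof}
We claim that if $r_Q(x,b)=0$, then \textsc{Final}$(Q,x,z')$ satisfies all equations in $Q$ and produces the outputs $y_Q(x,b)+G_Qz'$.
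The vector $r^0+R(x-x^0)$ equals $r^0(x,b)$, which lies in $\range H$ by hypothesis.
So the computed $z$ satisfies $r^0(x,b)+Hz=0$.
For a leaf, these are its equations.
For any other block, they say that each child is called with zero residual, and the claim follows by induction.
The hypothesis holds at the root because $b$ is consistent.

By \eqref{eq:invariant} with $b=0$, the kernel of $r_Q(\cdot,0)$ is the projection of $W(Q)$ on the inputs, which has dimension at least $t(Q)$.
The range of $G_Q$ consists of the outputs compatible with zero input, so its dimension is at most the number of outputs minus $t(Q)$.
Therefore $r_Q$ has at most $\delta(Q)$ entries and $G_Q$ has at most $\delta(Q)$ columns.
At a non-leaf block, the vectors $r^0$, $z$, and $z'$ thus have length at most $d(Q)\le B(Q)$.
Each of the $O(1)$ matrices applied there has one dimension at most $d(Q)$ and the other at most $B(Q)$.
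Each procedure visits every block once.
\end{proof}

\section{Grid Systems}
\label{sec:grid}

Fix a grid network $\N$ of side $L$ and width $O(1)$, and draw its shared wires as unit segments in the $(u,v)$-plane.
We insert copy nodes as needed so that each wire crosses at most one of the lines under discussion.
A region of the plane stands for the set of nodes it contains.
A segment of length $d\ge1$, or the boundary of a convex region of diameter $d\ge 1$, is crossed by $O(d)$ wires.

\subsection{Transmission Through Strips}

For $0\le\sigma\le1$, let $t(\sigma,y,w)$ be the transmission rank of the strip $y<u-\sigma v<y+w$ between the wires crossing its two sides.
Define
\[
T(\sigma,w)=\int_{\mathbb R}t(\sigma,y,w)\,dy.
\]
A strip is the composition of any two parallel strips into which it is cut.
By Lemma~\ref{lem:t}, $T(\sigma,w)$ is therefore nonincreasing in $w$.
Bounding $t$ by the number of wires on one side gives $0\le T(\sigma,w)=O(L^2)$.

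Let $m\ge2$ be a power of two.
Choose $\sigma=i/m$ at random, where $i\in\{1,\dots,m-1\}$ has probability proportional to $i(m-i)$, and write $\bar T(w)=\E\,T(\sigma,w)$.
These weights allow us to compare nearby directions without knowing that $T$ is regular in $\sigma$.

\begin{lemma}
\label{lem:slope}
$\E[T(\sigma-1/m,w)+T(\sigma+1/m,w)]\le2\bar T(w)+O(L^2/m^2)$.
\end{lemma}
\begin{proof}
With $T_i=T(i/m,w)$, summation by parts gives
\[
\sum_{i=1}^{m-1}i(m-i)(T_{i-1}+T_{i+1}-2T_i)=(m-1)(T_0+T_m)-2\sum_{i=1}^{m-1}T_i\le O(mL^2).
\]
The weights sum to $(m^3-m)/6$.
\end{proof}

\subsection{Tiles, Cells, and Collars}

Introduce the coordinates
\[
p=u-(\sigma-1/m)v,\qquad q=u-(\sigma+1/m)v,
\]
so that $(p+q)/2=u-\sigma v$ and $p-q=2v/m$.
Let $K=\lceil\log L\rceil$, and choose $p_0,q_0$ uniformly in $[0,2^K)$, independently of each other and of $\sigma$.
The \emph{lines of level $k$} form three families,
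\[
p\in p_0+2^k\Z,\qquad q\in q_0+2^k\Z,\qquad v\in\tfrac12+2^k\Z.
\]
Almost surely, the lines avoid the grid points and their intersections avoid the wires.
Each unit segment meets $O(1)$ lines, so it needs only $O(1)$ copy nodes.

The $p$-lines and $q$-lines of level $k$ cut the plane into \emph{tiles}, which are thin parallelograms of height $m2^k$.
The $v$-lines of level $k$ cut these into \emph{cells}, which are convex and have diameter $O(2^k)$.
For $k\le K$, there are $O(L^2/4^k)$ nonempty cells, and $O(L^2/2^k)$ wires cross the lines of level $k$.
Let $\N_k$ denote a network obtained by contracting each cell of level $k$.
A cell is a union of at most eight cells of the previous level.
Thus Lemma~\ref{lem:contract} reduces $\N$ to $\N_0$, and $\N_k$ to $\N_{k+1}$, at cost $O(L^2)$.

Algorithm~\ref{alg:window} instead advances from level $a$ to level $e=a+s$ in one step.
Its parameters satisfy
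\[
h=2\log m,\qquad s\ge2h,\qquad 2^e\le L,\qquad w=2^a,\qquad S=2^{a+h}=m^2w.
\]
Consider a cell of level $a+h$ in the tile $(p_1,p_1+S)\times(q_1,q_1+S)$.
The lines $p=p_1+w$ and $q=q_1+w$ cut it into at most four convex \emph{parts}, each a union of cells of level $a$.
The part with $p<p_1+w$ and $q>q_1+w$ is its \emph{$p$-collar}.
The \emph{$q$-collar} is defined symmetrically, and the part with $p<p_1+w$ and $q<q_1+w$ is the \emph{corner}.
Splitting the collars removes dependencies that cross a tile boundary but die out close to it.
Tensor network renormalization~\cite{EV} removes short-range correlations before coarsening for a similar purpose.

\begin{algorithm}[ht]
\caption{$\N_e=$ Advance($\N_a$)}
\label{alg:window}
\begin{algorithmic}[1]
\Require $\N_a$, with parameters as above.
\Ensure A reduction of $\N_a$ to $\N_e$.
\State Form $\N^\circ$ from $\N_a$ by setting to zero and deleting the wires that cross lines of level $e$. This is the union of the interior systems of the cells of level $e$.
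\State In $\N^\circ$, contract each part of each cell of level $a+h$.\label{li:parts}
\State Split each $p$-collar by Lemma~\ref{lem:split}, with $X$ its wires crossing $p=p_1$ and $Y$ all its other wires. Move the node holding $X$ into the cell across that line, so that the new wires cross the line in place of $X$. Treat the $q$-collars symmetrically.\label{li:split}
\State Contract the $O(1)$ nodes now in each cell of level $a+h$, obtaining $\N^*$.\label{li:cells}
\State Apply Algorithm~\ref{alg:march} to $\N^*$ within each cell of level $e$. Together with lines \ref{li:parts}--\ref{li:cells}, this gives a solver for $\N^\circ$.\label{li:march}
\State Using this solver in Lemma~\ref{lem:contract}, contract the cells of level $e$ in $\N_a$.
\end{algorithmic}
\end{algorithm}

The hierarchy in line~\ref{li:march} is defined as follows.
For $a+h\le j\le e$, a \emph{$j$-block} is the intersection of a tile of level $j$ with a cell of level $e$.
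The children of a $(j+1)$-block are the $j$-blocks it contains, ordered lexicographically by $p$ and $q$.
An $(a+h)$-block is cut successively by the $v$-lines of levels $a+h+\log m,\dots,a+h$, with the pieces ordered by $v$.
Each cut gives at most two children, and the final pieces are the nodes of $\N^*$.
Empty blocks are omitted.

With this ordering, the inputs of a $j$-block are the wires on its sides of smaller $p$ and smaller $q$, and its outputs are the wires on the opposite sides.
Splitting never increases the number of wires on a side of a cell.
So a block of diameter $d\ge1$ still has $O(d)$ boundary wires.

\subsection{Cost Analysis}

Let $\Delta_j$ be the total deficiency of all $j$-blocks of $\N^*$, and let
\[
D=\bar T(2^a)-\bar T(2^e)\ge0.
\]

\begin{lemma}
\label{lem:deficiency}
For $a+h\le j<e$,
\[
\E\,\Delta_j=O\big(2^{-j}(L^2/m^2+D)+2^{-e}L^2\big).
\]
\end{lemma}
\begin{proof}
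Let $\beta_j$ count the wires of $\N^*$ that cross $p$-lines or $q$-lines of level $j$.
Each lies on the boundary of two $j$-blocks, and these blocks have no other boundary wires.
Hence $\Delta_j=2\beta_j-2\sum_Qt(Q)$, where $Q$ ranges over the $j$-blocks.

\emph{Upper bound on $\beta_j$.}
Fix a line $p=p_1$ of level $j$.
If it has level $e$, no wire of $\N^*$ crosses it.
Otherwise, consider the strip $p_1<p<p_1+w$ in the original network.
Within the strip, set to zero the wires that cross a $v$-line of level $a+h$ or a line $q\in q_0+\{0,w\}+S\Z$.
Inside the grid, there are $O(L/S)$ cuts of the first kind, each of length $w$.
Since $mS\le L$, there are $O(L/(mS))$ cuts of the second kind, each of length $O(mw)$.
The number of wires set to zero is thus $O(Lw/S)=O(L/m^2)$.

The strip is now a direct sum of $p$-collars and corners.
By Lemma~\ref{lem:t}(a,b), the transmission ranks of its collars sum to at most $t(\sigma-1/m,p_1,w)+O(L/m^2)$.
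Restoring the cut wires of each collar, as members of $Y$, raises this sum by $O(L/m^2)$.
The result bounds the number of new wires that line~\ref{li:split} puts across $p=p_1$.
All other wires across $p=p_1$ enter corners.
They cross $O(L/(mS))$ segments of length $O(mw)$, so they also number $O(L/m^2)$.

Only $O(L/2^j)$ of these strips meet the grid.
Summing over them, treating the $q$-lines symmetrically, and averaging over the shifts gives
\begin{align}
\E\,\beta_j&\le2^{-j}\big(\E[T(\sigma-1/m,w)+T(\sigma+1/m,w)]+O(L^2/m^2)\big)\notag\\
&\le2^{1-j}\bar T(2^a)+O(2^{-j}L^2/m^2),\label{eq:upper}
\end{align}
where the second inequality is Lemma~\ref{lem:slope}.

\emph{Lower bound on $\sum_Qt(Q)$.}
Give the index $(i,i')$ to the tile of level $j$ whose smallest coordinates are $p_0+i2^j$ and $q_0+i'2^j$.
Call the tiles with $i+i'=\ell$ \emph{column $\ell$}.
Tiles that share a side lie in consecutive columns.
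On column $\ell$, the function $u-\sigma v$ takes values in $[y_\ell,y_\ell+2^j]$, where $y_\ell=(p_0+q_0)/2+\ell2^{j-1}$.
Let $R_\ell$ be the strip
\[
y_\ell-2^{j-1}<u-\sigma v<y_\ell+3\cdot2^{j-1}
\]
in the original network.
It contains the column and every collar that gives a node to the column in line~\ref{li:split}.

Set to zero the $J_\ell$ wires in $R_\ell$ that cross lines of level $e$.
Then perform just those contractions and splittings that produce the nodes of $\N^*$ in column $\ell$.
These operations do not change the boundary space of the strip.
The strip is now a composition of three relations: that of the nodes before the column, the direct sum of the spaces $W(Q)$ of the $j$-blocks in the column, and that of the nodes after it.
Lemma~\ref{lem:t} gives
\[
\sum_{Q\text{ in column }\ell}t(Q)\ge t(\sigma,y_\ell-2^{j-1},2^{j+1})-J_\ell.
\]
Each point lies in at most four of the strips, so $\sum_\ell J_\ell=O(2^{-e}L^2)$.
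The numbers $y_\ell$ form a uniformly shifted progression with step $2^{j-1}$.
Since $j+1\le e$, we obtain
\begin{equation}
\label{eq:lower}
\E\sum_Qt(Q)\ge2^{1-j}\bar T(2^e)-O(2^{-e}L^2).
\end{equation}
Subtracting \eqref{eq:lower} from \eqref{eq:upper} proves the lemma.
\end{proof}

\begin{lemma}
\label{lem:window}
The reduction in Algorithm~\ref{alg:window} has expected cost
\[
O\big((h+s/m)L^2+smD\big).
\]
\end{lemma}
\begin{proof}
Carry out line~\ref{li:parts} one level at a time, contracting the intersections of each part with the cells of levels $a+1,\dots,a+h$.
These intersections are convex, so each level costs $O(L^2)$.
Lines~\ref{li:split} and~\ref{li:cells} cost $O(L^2)$.
The last line doubles the cost of the solver and adds $O(L^2)$.
It remains to evaluate the bound of Theorem~\ref{thm:march}.

The leaves contribute $O(L^2/S^2)\cdot O(S^2)=O(L^2)$.
The blocks formed at level $i$ have total boundary $O(L^2/2^i)$ if they are $i$-blocks, and $O(L^2/S)$ if they are pieces of $(a+h)$-blocks.
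Hence $\sum_Q(B(Q)+1)=O(L^2)$.
As $d(Q)\le B(Q)$, only $\sum_Qd(Q)B(Q)$ is left.

A $j$-block has diameter $O(\min(m2^j,2^e))$.
By Lemma~\ref{lem:deficiency}, the $(j+1)$-blocks contribute in expectation
\begin{equation}
\label{eq:level}
O(\min(m2^j,2^e))\,\E\,\Delta_j=O\big(L^2/m+mD+L^2\min(m2^{j-e},1)\big).
\end{equation}
The sum over $j$ is $O(sL^2/m+smD+hL^2)$.

Finally, consider the pieces into which the $v$-lines of level $i$ cut the $(a+h)$-blocks, where $S\le2^i\le mS$.
They have diameter $O(2^i)$, and by \eqref{eq:subdivide} their total deficiency is at most $\Delta_{a+h}+O(L^2/2^i)$.
Their parents therefore contribute $O(2^i\Delta_{a+h}+L^2)$.
The sum over $i$ is $O(mS\Delta_{a+h}+hL^2)$.
Since $mS\le2^e$, the first term is bounded in expectation by \eqref{eq:level} with $j=a+h$.
\end{proof}

\begin{theorem}
\label{thm:grid}
Over any field, a grid network of side $L$ with $O(c)$ scalar wires and equations at each node has a solver with $O(L^2\varphi(L))$ $c$-gates.
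\end{theorem}
\begin{proof}
We may assume $L$ is large.
With a single choice of $\sigma,p_0,q_0$, apply Algorithm~\ref{alg:window} for $a=0,s,2s,\dots$ as long as $2^{a+s}\le L$.
Contract the remaining $O(s)$ levels one at a time, and solve the final $O(1)$ nodes by a dense product.
The values of $D$ telescope to at most $\bar T(1)=O(L^2)$.
By Lemma~\ref{lem:window}, the expected size of the solver is
\[
O\Big(L^2\Big(\frac{K\log m}{s}+\frac Km+sm\Big)\Big).
\]
Take $s=\lceil K^{1/3}(\log K)^{2/3}\rceil$, and let $m$ be a power of two within a factor of two of $(K/\log K)^{1/3}$.
Then $s\ge2h$, and each of the three terms is $O(K^{2/3}(\log K)^{1/3})$.
Some choice of $\sigma,p_0,q_0$ gives at most the expected size.
\end{proof}

We now return to ordinary gates.

\begin{corollary}
\label{cor:finite}
Over a fixed finite field, a grid network of side $L$ and width $O(1)$ has a solver of size $O(L^2)$.
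\end{corollary}
\begin{proof}
Pad the grid so that $L=2^K\ge2$.
Let $\mathcal M_k$ be obtained by contracting the aligned squares of side $2^k$.
It is a grid network of width $O(2^k)$, and $\mathcal M_1$ is reached at cost $O(L^2)$.

If $2k\le K$, each aligned square of side $2^{2k}$ is a grid of side $2^k$ in $\mathcal M_k$.
Apply Theorem~\ref{thm:grid} and Lemma~\ref{lem:contract} to it with $c=2^k$.
This reduces $\mathcal M_k$ to $\mathcal M_{2k}$ using $O(L^2\varphi(2^k)/c^2)$ $c$-gates in total.
By Proposition~\ref{prop:lupanov}, these amount to
\[
O\big(L^2\varphi(2^k)/k\big)=O\big(L^2k^{-1/4}\big)
\]
ordinary gates.
If $k\le K<2k$, Theorem~\ref{thm:grid} solves all of $\mathcal M_k$ within the same bound.
The sum over $k=1,2,4,\dots$ is $O(L^2)$.
\end{proof}

\section{Planar Systems from Grid Systems}
\label{sec:planar}

A planar graph need not have a grid layout of linear area~\cite{Leighton}, so Theorem~\ref{thm:grid} does not apply to it directly.
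We first isolate a subnetwork that satisfies a two-dimensional isoperimetric inequality.
Such a subnetwork fits into linear area once a small fraction of its nodes has been contracted.

\subsection{Crossbars and Heavy Sets}

A node can be simulated on a square of grid points by a \emph{crossbar}.
Each wire is assigned a row, along which its value is copied.
Each equation is assigned a column, down which its partial sums are accumulated.
With $O(1)$ wires per row and $O(1)$ equations per column, the crossbar has width $O(1)$, and the reduction has cost zero.
In particular, a node with $k$ wires and at most $k$ equations can be replaced by a $k\times k$ crossbar of width at most four.
The wires enter one side in any prescribed order, so planarity is preserved.

Call a set $X$ of nodes \emph{heavy} if $|X|>2|\partial X|^2$.
Contracting a heavy set and replacing it by a crossbar at least halves its number of nodes.

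\begin{lemma}
\label{lem:heavy}
Let $X$ be an inclusion-minimal heavy set.
For $Y\subseteq X$, let $e(Y)$ count the wires between $Y$ and $X\setminus Y$.
Then
\begin{equation}
\label{eq:iso}
|Y|\le72\,e(Y)^2\qquad\text{whenever }|Y|\le\tfrac23|X|.
\end{equation}
In particular, $X$ is connected.
\end{lemma}
\begin{proof}
Let $n=|X|$ and $0<k=|Y|\le2n/3$.
Neither $Y$ nor $X\setminus Y$ is heavy, so
\[
\sqrt k+\sqrt{n-k}\le\sqrt2\,(|\partial X|+2e(Y))<\sqrt n+2\sqrt2\,e(Y).
\]
Also $\sqrt n-\sqrt{n-k}=k/(\sqrt n+\sqrt{n-k})\le\frac23\sqrt k$.
Hence $\sqrt k\le6\sqrt2\,e(Y)$.
\end{proof}

\subsection{Layout via Circle Packing}

We use two published results.
The first is Koebe's theorem with the normalization of Spielman and Teng~\cite{ST}.
Every planar graph with at least five vertices has a family of caps on the unit sphere, one per vertex and with disjoint interiors, such that caps of adjacent vertices touch and the centers of the caps, as unit vectors, sum to zero.
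The second is the Hardy--Littlewood inequality on the sphere~\cite[Chapter~I]{Stein}.
If $B(z,r)$ is the cap of geodesic radius $r$ about $z$, and $Mg(z)$ is the supremum over $r$ of the average of $|g|$ on $B(z,r)$, then $\int(Mg)^2=O(\int g^2)$.
The proof below combines a Whitney covering with cuts along circles, as in geometric separator theorems~\cite{MTTV}.

\begin{lemma}
\label{lem:layout}
Consider a planar network of width at most $6$ whose set $X$ of $n$ nodes satisfies \eqref{eq:iso}.
After copy nodes are inserted, there are disjoint node sets of total size at most $n/16$ with the following property.
If their interior systems have solvers of total size $\tau$, then the network reduces at cost $2\tau+O(n)$ to a grid network of side $O(\sqrt n)$ and width $O(1)$.
\end{lemma}
\begin{proof}
We may assume $n$ is large.
The proof uses two small constants: $\eta\le1/9$ is chosen first, and $\epsilon<1$ afterwards.

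\emph{A density threshold.}
Take caps $D_v$ as above, with radii $r_v$.
Draw each shared wire along two radii through a point of tangency, and let $\mu$ be the length measure of all wires.
Since $\sum_vr_v^2=O(1)$, the total length is $O(\sqrt n)$.
The function $g=\sum_v\mathbf 1_{D_v}/r_v$ has $\int g^2=O(n)$.
With $\Omega_\lambda=\{Mg>\lambda\}$, it follows that
\[
\sum_{\lambda\in\{\sqrt n,\,2\sqrt n,\,4\sqrt n,\dots\}}\lambda^2\operatorname{area}(\Omega_\lambda)\le\frac43\int(Mg)^2=O(n).
\]
We may thus fix $\lambda$ between $\sqrt n$ and $C_\epsilon\sqrt n$ with $\lambda^2\operatorname{area}(\Omega_\lambda)\le\epsilon n$.
Let $G$ be the complement of $\Omega_\lambda$, which is nonempty.

For $z\in G$ and $r\ge1/\lambda$, we have $\mu(B(z,r))=O(\lambda r^2)$.
Indeed, the caps $D_v$ with $r_v\le r$ that meet $B(z,r)$ lie in $B(z,3r)$, and each carries length $O(r_v)=O(\int_{D_v}g)$.
Only $O(1)$ larger caps meet $B(z,r)$, and each contributes $O(r)$.

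Define the $\eta$-Lipschitz function $\rho(z)=\max(1/\lambda,\eta\dist(z,G))$.
Enclosing $B(z,3\rho(z))$ in a cap centered in $G$ gives, for every $z$,
\begin{equation}
\label{eq:length}
\mu(B(z,3\rho(z)))=O_\eta(\lambda\rho(z)^2).
\end{equation}

\emph{A partition into pieces.}
Choose a maximal family of disjoint caps $B(z_i,\rho_i/4)$, where $\rho_i=\rho(z_i)$.
By maximality and the Lipschitz bound, the caps $B(z_i,\rho_i)$ cover the sphere.
Call $i$ and $j$ \emph{neighbors} if $\dist(z_i,z_j)\le3(\rho_i+\rho_j)$.
Neighbors have radii within a factor of two, so each $i$ has $O(1)$ of them.
Similarly, a point $z\in B(z_i,\rho_i/(2\eta))$ has $\rho_i/2\le\rho(z)\le3\rho_i/2$.
Each point therefore lies in $O_\eta(1)$ of these enlarged caps.

Subdivide each wire longer than $1/\lambda$ into arcs with lengths between $1/(2\lambda)$ and $1/\lambda$.
This adds $O(\lambda\sqrt n)$ copy nodes.
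By \eqref{eq:length} and averaging over the radius, there is a cap $B_i$ about $z_i$, of radius between $\rho_i$ and $2\rho_i$, whose boundary avoids the nodes and meets $O_\eta(\lambda\rho_i)$ wires.
Let the piece $P_i$ consist of the nodes in $B_i$ that lie in no earlier $B_j$.
A wire between $P_i$ and $P_j$ forces $i$ and $j$ to be neighbors, and it crosses the boundary of $B_{\min(i,j)}$.
Hence $|\partial P_i|=O_\eta(\lambda\rho_i)$.

The radius of $B_i$ is at most $\pi/3$.
Since the centers of the $D_v$ sum to zero, $B_i$ contains at most $2n/3$ original nodes.
The set $Y$ of original nodes in $P_i$ has $e(Y)\le|\partial P_i|$, so \eqref{eq:iso} gives $|Y|=O_\eta(\lambda^2\rho_i^2)$.
By \eqref{eq:length}, the number of copy nodes in $P_i$ obeys the same bound.

Call $P_i$ \emph{large} if $\rho_i>1/\lambda$.
In that case $B(z_i,\rho_i/4)\subseteq\Omega_\lambda$.
The large pieces therefore have total size $O_\eta(\lambda^2\operatorname{area}(\Omega_\lambda))=O_\eta(\epsilon n)$, which is at most $n/16$ for small $\epsilon$.
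These are the sets in the statement.
Every other piece has $O(1)$ nodes, so all pieces can be contracted at cost $2\tau+O(n)$.

\emph{Placement on the grid.}
The sphere is bi-Lipschitz equivalent to two unit squares glued along their boundaries.
Folding the squares together gives a Lipschitz map $\Phi$ onto $[0,1]^2$ with at most two preimages per point.
For any $z$ and any $x\in[0,1]^2$, some preimage of $x$ is within distance $O(|\Phi(z)-x|)$ of $z$.

Let $Z_i$ be the square of integer points within $\ell_\infty$-distance $\Lambda\lambda\rho_i$ of $\lambda\Phi(z_i)$.
For a large absolute constant $\Lambda$, the intersection $Z_i\cap Z_j$ of any two neighbors contains a square with at least $\lambda\rho_i$ points per side.
If $x\in Z_i$, the point of $[0,1]^2$ nearest to $x/\lambda$ has a preimage within distance $O(\Lambda\rho_i)$ of $z_i$.
Choose $\eta$ so that this distance is less than $\rho_i/(2\eta)$.
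Then each integer point lies in $O(1)$ of the squares $Z_i$.

Assign the wires between $P_i$ and $P_j$ to points on the diagonal of their common square, with $O(1)$ wires per point.
Simulate the contracted piece $P_i$ by a crossbar on $Z_i$, in which each wire uses the row of its assigned point.
At that point, equate its copies in the two crossbars.
Each row of $Z_i$ carries $O(1)$ wires, and the $O(\lambda\rho_i)$ equations can be spread with $O(1)$ per column.
Superimposing the crossbars gives a grid network of width $O(1)$ and side $O(\lambda)=O(\sqrt n)$.
\end{proof}

\subsection{Planar Solver}

Let $\psi=\varphi$ over a general field and $\psi=1$ over a fixed finite field.

\begin{theorem}
\label{thm:planar}
A planar network with $n$ nodes and width at most $6$ has a solver of size $O(n\psi(n))$.
\end{theorem}
\begin{proof}
We prove the bound $Cn\psi(n)$ by induction on $n$, for a large constant $C$.
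While the network is nonempty, its full node set is heavy, so it has a minimal heavy set $X$.
Contract $X$ and replace the resulting node by a crossbar with $|\partial X|^2$ nodes.
Since $X$ is connected, the network stays planar, and its width stays at most $6$.
Each step lowers the number of nodes by at least $|X|/2$.
The process thus ends with the empty network, and the chosen sets satisfy $|X|\le n$ and $\sum|X|\le2n$.

The interior system of each $X$ satisfies the hypothesis of Lemma~\ref{lem:layout}.
By induction, the sets provided by that lemma have solvers of total size at most $C|X|\psi(n)/16$.
Theorem~\ref{thm:grid} or Corollary~\ref{cor:finite} solves the resulting grid network.
So the interior system of $X$ has a solver of size $(C/8+O(1))|X|\psi(n)$, and contracting $X$ costs $(C/4+O(1))|X|\psi(n)$.
The total is $(C/2+O(1))n\psi(n)$, with an implied constant independent of $C$.
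This closes the induction.
\end{proof}

\begin{corollary}
\label{cor:main}
Let $A$ be a matrix with at most $n$ rows and columns.
Suppose $A$ is square with a planar graph, or its bipartite row--column graph is planar, or it is local.
Then $A$ has a solver of size $O(n(\log n)^{2/3}(\log\log n)^{1/3})$ over any field, and of size $O(n)$ over any fixed finite field.
If $A$ is nonsingular, the solver computes $b\mapsto A^{-1}b$.
\end{corollary}
\begin{proof}
The bipartite graph of $A$ is the graph of the square matrix $\left[\begin{smallmatrix}0&A\\0&0\end{smallmatrix}\right]$, so the second case reduces to the first.
Apply Proposition~\ref{prop:convert}, followed by Theorem~\ref{thm:planar} in the planar case and by Theorem~\ref{thm:grid} or Corollary~\ref{cor:finite} in the local case.
\end{proof}

The linear bound is optimal, since computing prefix sums, which inverts a bidiagonal matrix, already needs $n-1$ gates.

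\begin{corollary}
Over a fixed finite field, every linear code of length $n$ whose parity-check matrix is local or has a planar Tanner graph has a systematic encoding circuit of size $O(n)$.
\end{corollary}
\begin{proof}
Delete redundant checks, and order the columns of the parity-check matrix as $[H_1\ H_2]$ with $H_1$ nonsingular.
The encoder is $x\mapsto(-H_1^{-1}H_2x,\,x)$.
The matrix $H_2$ has $O(n)$ nonzeros, and Corollary~\ref{cor:main} applies to $H_1$.
\end{proof}

\section{Conclusion}

The $\Omega(n\log n)$ fill bound for two-dimensional problems limits elimination orderings, but it does not extend to exact solvers in general.
Over finite fields, the worst-case cost per right-hand side of a planar system is $\Theta(n)$.
Over infinite fields, we obtain $O(n(\log n)^{2/3}(\log\log n)^{1/3})$, and we do not know whether $O(n)$ is attainable.

Our theorems bound the size of the circuit rather than the time needed to find it.
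For grids, the proof is a randomized construction using polynomially many field operations.
For general planar graphs, it also uses minimal heavy sets and circle packings, and we have not analyzed the construction time.
The constants in that case are very large.
Marching is also known to amplify rounding errors~\cite{BankRose}, and it remains open whether a backward stable solver can beat $n\log n$ on all planar systems.

\end{document}
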